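\documentclass[reqno,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{notn}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
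\newcommand{\fj}{\mathfrak j}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\bG}{\mathbb G}

\begin{document}

\title{Resolution of Wild Quotient Singularities with Sylow Subgroup of Order $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study quotients $V/G$ of representations of finite groups over an algebraically closed field of characteristic $p$. We show that $V/G$ has a projective log resolution, in every dimension, whenever $p^2$ does not divide $|G|$. More generally, we resolve the quotient of any locally linear action whose stabilizers have Sylow $p$-subgroups inside one-parameter groups $\{\exp(aN)\}$ with $N^p=0$. The proof orders the scales at which a point approaches the fixed loci, together with one more scale measuring wild inertia, and shows that the resulting quotient is locally toric.
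\end{abstract}

\tableofcontents

\section{Introduction}

Quotients of smooth varieties by finite groups are among the most familiar singular varieties. In characteristic $p>0$ they are also a central case of the resolution problem: by de Jong's theorem, every variety over an algebraically closed field has a purely inseparable alteration with quotient singularities \cite{dJ}. If the order of the group is prime to $p$, the quotient can be resolved \cite{Buo,BR}. Otherwise the quotient is called \emph{wild}. It need not be Cohen--Macaulay or log canonical, and the existence of a resolution is an open problem even for linear actions; see \cite{IS} and \cite[\S\S5--6]{Yas}.

Some cases are known. Varieties of dimension at most three have resolutions \cite{CP}, and Hilbert schemes resolve symmetric powers of smooth surfaces \cite{Fog}. In arbitrary dimension, the closest results concern group schemes of order $p$. Posva, R\"osler and Yasuda \cite{PRY} treat linear actions of $\alpha_p$ by a weighted blowup. Fan and Li \cite{FL} study the corresponding blowup for linear actions of $\bZ/p$. Using a criterion of Kir\'aly and L\"utkebohmert \cite{KL}, they show that its quotient is locally a tame cyclic quotient of a regular scheme. Together with the tame case, this resolves $V/(\bZ/p)$. (Resolution in full generality has been announced in the preprints \cite{Hu,Tian}. To our knowledge these have not been verified, and we do not use them.)

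In the tame case, one passes from cyclic groups to general groups by blowing up until the stabilizers are abelian. In the wild case this creates a difficulty. A Sylow subgroup is usually not normal, so the weighted blowups attached to its conjugates interfere with each other. One can first separate the wild fixed loci by blowing up, but the action is then no longer linear. This leads to the first general case of the problem.

\begin{quest}
Let $G\subset\GL(V)$ be a finite group whose order is divisible by $p$ exactly once. Does $V/G$ have a resolution of singularities?
\end{quest}

We show that it does. For a faithful action of $G$ on a smooth variety $X$, let $X^\circ$ be the locus where the action is free. By a \emph{log resolution} of $X/G$ we mean a projective birational morphism $Y\to X/G$ from a smooth variety, which is an isomorphism over $X^\circ/G$, such that the complement of $X^\circ/G$ in $Y$ is a simple normal crossings divisor. If no nontrivial element fixes a divisor pointwise, then $X^\circ/G$ is the whole smooth locus of $X/G$, by purity of the branch locus.

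\begin{thm*}[\ref{T:linear}]
Let $G\subset\GL(V)$ be a finite group with $p^2\nmid|G|$. Then $V/G$ has a log resolution.
\end{thm*}

There is no restriction on $p$, on $\dim V$, or on the structure of $G$ at other primes. This is a case of a more general statement, whose terms are defined in \S2.

\begin{thm*}[\ref{T:main}]
Let a finite group $G$ act faithfully and locally linearly on a smooth quasi-projective variety $X$. Suppose that for every $x\in X$, a Sylow $p$-subgroup of $G_x$ is exponential in $\GL(T_xX)$. Then $X/G$ has a log resolution.
\end{thm*}

The second theorem allows Sylow subgroups of arbitrarily large order. For example, it applies to $\mathrm{SL}_2(\mathbb F_{p^e})$ acting on tuples of binary forms of degree less than $p$. It does not settle the problem for all finite groups: general representations of $\bZ/p^2$ and $(\bZ/p)^2$ are not covered (see Remark \ref{R:limit}).

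The construction has two steps. The first is the wonderful model of the arrangement of fixed loci \cite{DP}. At each of its points the distances to the fixed loci are sorted into levels, with scales $s_1,\ldots,s_r$, and the stabilizer has a normal Sylow subgroup $K$. The second step introduces a scale $\tau$, which measures how far $K$ moves a point \emph{relative to the $s_i$}, and totally orders the monomials $s_i\tau^j$. Once they are ordered, the space is locally a torus quotient of an open subset of a vector bundle over a toric variety. On this open subset $K$ degenerates to a finite flat group scheme acting freely. So the wild quotient is smooth over the toric base, and W{\l}odarczyk's resolution of locally toric varieties \cite{Wlo} finishes the proof.

Several of these ingredients have precedents. Wonderful models were used to abelianize stabilizers in characteristic zero in \cite{BG,FK}. Charts with one parameter for each level are used for the braid arrangement in \cite{Uly} and \cite[\S3.2]{Rob}. Presenting a blowup as a torus quotient follows \cite{Wlo2}. The weights attached to the powers of a nilpotent operator come from \cite{PRY,FL}, and the degenerate group scheme appears in \cite{FL} for sums of Jordan blocks of size two.

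\subsection*{Connections to the wild McKay correspondence}
Yasuda asks whether the stringy motive of $V/G$, for $G$ without pseudo-reflections, has a finite rational expression whenever it converges. He observes that a log resolution would give an affirmative answer \cite[\S5]{Yas}. Theorem \ref{T:linear} supplies one when $p^2\nmid|G|$.

\subsection*{Notation}
We work over an algebraically closed field $k$ of characteristic $p>0$. Varieties are irreducible, and points are closed unless stated otherwise. Toric varieties are normal, and an \emph{affine monoid} is a finitely generated saturated submonoid of a lattice. We write $G_x$ for a stabilizer, $\overline{\fa}$ for the integral closure of an ideal, and $A_0$ for the degree zero part of a graded ring. Throughout, $M=(p-1)!$.

\section{Preliminaries on group actions}

\subsection{Exponential subgroups}
Let $N$ be an endomorphism of a vector space with $N^p=0$. Put $\exp(aN)=\sum_{j<p}a^jN^j/j!$. The map $a\mapsto\exp(aN)$ is a homomorphism from $\bG_a$.

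\begin{defn}
A finite subgroup of $\GL(V)$ is \emph{exponential} if it is contained in $\{\exp(aN):a\in k\}$ for some $N$ with $N^p=0$.
\end{defn}

This property passes to subgroups, to conjugates and to the dual representation.

\begin{lem}\label{L:exp}
\begin{enumerate}
\item Every subgroup of order $p$ is exponential.
\item Let $\gamma=\exp(aN)$ with $a\ne0$, and let $F$ be a $\gamma$-stable subspace. Then $F$ is $N$-stable, and $(\gamma-1)^jF=N^jF$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\gamma^p=1$ then $(\gamma-1)^p=0$. The exponential and the logarithm, truncated below degree $p$, are mutually inverse on such operators. This proves (1), and shows in (2) that $N$ is a polynomial in $\gamma$. Finally, $\gamma-1$ is the product of $N$ and a unit of $k[N]$.
\end{proof}

\subsection{Locally linear actions}

\begin{defn}
An action of a finite group $G$ on a smooth variety $X$ is \emph{locally linear} if, for every $x\in X$, the surjection $\fm_x\to\fm_x/\fm_x^2$ has a $G_x$-equivariant $k$-linear section.
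\end{defn}

Such a section gives a $G_x$-equivariant isomorphism of henselian local rings
\begin{equation}\label{E:hensel}
\cO^h_{T_xX,0}\cong\cO^h_{X,x}.
\end{equation}

\begin{ex}\label{Ex:linear}
A representation is locally linear, since translation by $x$ commutes with $G_x$. The permutation action of a subgroup of $\mathfrak S_n$ on $Z^n$, for $Z$ smooth, is locally linear: at $(z_1,\ldots,z_n)$, use the same local coordinates on the factors for which the $z_i$ coincide.
\end{ex}

\subsection{Locally toric pairs}
Let $Y$ be a variety and $\Delta\subset Y$ a closed subset. We call $(Y,\Delta)$ \emph{locally toric} if every point has an \'etale neighborhood with an \'etale map to a toric variety, under which $\Delta$ is the preimage of a torus-invariant divisor (possibly empty). The local models need not be compatible with each other.

\begin{thm}[{\cite[Theorem 7.17.1]{Wlo}}]\label{T:wlo}
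Let $(Y,\Delta)$ be locally toric. There is a projective birational morphism $f:Y'\to Y$ with $Y'$ smooth, which is an isomorphism over the smooth locus of $Y$, such that $f^{-1}(\Delta\cup\operatorname{Sing}Y)$ is a normal crossings divisor.
\end{thm}

Blowing up strata of this divisor makes its crossings simple.

\section{The wonderful model of the fixed loci}

In \S\S3--4, $G$ is a finite group acting faithfully on a smooth quasi-projective variety $X$.

\subsection{Constructing the space}

\begin{const}\label{C:X1}
For a subgroup $H\ne1$, let $I_H$ be the ideal of the fixed scheme $X^H$. Let $X_1\to X$ be the normalized blowup of $\prod_{H\neq1}I_H$, and put $\cJ_H=I_H\cO_{X_1}$.
\end{const}

The group $G$ acts on $X_1$, and $X_1\to X$ is an isomorphism over $X^\circ$. Each $\cJ_H$ is invertible, and so is $\cJ_H+\cJ_{H'}=\cJ_{\langle H,H'\rangle}$. Hence the stalks of the $\cJ_H$ at any point are totally ordered by inclusion.

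All local computations take place in the following setting. We reduce to it in \S5.

\begin{hyp}\label{H:local}
$X=V$ is a faithful representation of $G\neq1$, a Sylow $p$-subgroup of $G$ is exponential, and $x_1\in X_1$ is a point over $0$. We write $W=V^*$, $\cO_1=\cO_{X_1,x_1}$ and $G_1=G_{x_1}$.
\end{hyp}

Here $I_H$ is generated by the nonzero subspace $F_H=\sum_{h\in H}(h-1)W$ of $W$.

\begin{notn}\label{N:levels}
Let $\fj_1\subsetneq\cdots\subsetneq\fj_r$ be the distinct ideals among the $\cJ_H\cO_1$. They are proper, since $x_1$ lies over $0$. Put $\fj_{r+1}=\cO_1$.
\begin{enumerate}
\item The \emph{level} $i(H)$ is defined by $\cJ_H\cO_1=\fj_{i(H)}$. Choose $\ell_H\in F_H$ generating this ideal.
\item For $i\le r$, let $\ell_i$ be one of the $\ell_H$ with $i(H)=i$. Put $\ell_{r+1}=1$.
\item Put $F_i=W\cap\fj_i$, so that $F_1\subset\cdots\subset F_{r+1}=W$ and $F_H\subset F_{i(H)}$.
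\item Define a linear form $v_i$ on $F_i$ by $v_i(\ell)=(\ell/\ell_i)(x_1)$. Note that $v_{r+1}=0$ and $v_{i(H)}(\ell_H)\ne0$.
\end{enumerate}
\end{notn}

The group $G_1$ permutes the $\fj_i$ and preserves their order, so it preserves each $\fj_i$ and each $F_i$. For $i\le r$, the subgroup $H$ generated by all subgroups of level $i$ is normalized by $G_1$ and has level $i$.

\subsection{Level charts}
Introduce variables $t_1,\ldots,t_r$, and put $s_i=t_i\cdots t_r$ and $s_{r+1}=1$. Grade $k[V][t^{\pm1}]$ by $\bZ^r$, with $k[V]$ in degree zero, and let $G_1$ act through $k[V]$. Define
\[
y=\prod_{H\ne1}\prod_{g\in G_1}\frac{g\ell_H}{s_{i(H)}},\qquad
S=k[t_1,\ldots,t_r]\big[F_i/s_i:1\le i\le r+1\big][y^{-1}].
\]
The element $y$ is $G_1$-invariant, so $G_1$ acts on $S$. Let $\varphi:S\to k(V)$ be the $k[V]$-algebra map with $\varphi(t_i)=\ell_i/\ell_{i+1}$. Then $\varphi(s_i)=\ell_i$, and $\varphi$ is the identity on $S_0\subset k(V)$.

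\begin{prop}\label{P:chart1}
The ring $S$ is smooth over $k[t_1,\ldots,t_r]$, one has $\varphi(S)\subset\cO_1$, and $\cO_1$ is a localization of $S_0$.
\end{prop}

\begin{proof}
Choose a basis of $W$ adapted to the flag $F_\bullet$, and divide each basis vector by $s_i$, where $F_i$ is the first subspace containing it. Then $S$ is a localization of the polynomial ring over $k[t]$ on these elements. This gives smoothness, and shows that $S_0$ is normal.

By Notation \ref{N:levels}, $\varphi$ sends $t_i$ and $F_i/s_i$ into $\cO_1$, and it sends each factor of $y$ to a unit. Thus $S_0\subset\cO_1$. Since $\ell_H/s_{i(H)}$ is a unit of $S$, we have $F_H/\ell_H\subset S_0$. So every $I_HS_0$ is principal. Apply Lemma \ref{L:recognize} to the localization of $S_0$ at $S_0\cap\fm_{x_1}$.
\end{proof}

\subsection{Stabilizers}

\begin{prop}\label{P:stabilizer}
The group $G_1$ has a normal $p$-subgroup $K$ such that $G_1/K$ is abelian of order prime to $p$. For $g\in K$ and every $i$, the form $v_i$ vanishes on $(g-1)F_i$.
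\end{prop}

\begin{proof}
The group $G_1$ acts on the line $\fj_i/\fm_{x_1}\fj_i$ by a character. Let $K$ be the intersection of the kernels of these characters. Then $G_1/K$ embeds in $(k^\times)^r$. The form $v_i$ is the natural map from $F_i$ to this line, which gives the last claim.

Suppose that $g\in K$ is nontrivial of order prime to $p$, and put $H=\langle g\rangle$. Since $g$ is semisimple,
\[
F_H=(g-1)W=(g-1)F_H\subset(g-1)F_{i(H)}.
\]
Then $v_{i(H)}(\ell_H)=0$, a contradiction. So $K$ is a $p$-group.
\end{proof}

\begin{notn}\label{N:wild}
Suppose $K\ne1$. By Hypotheses \ref{H:local}, $K$ acts on $W$ as $\{\exp(cN):c\in\Gamma\}$, where $N^p=0$ and $\Gamma\subset k$ is a finite additive subgroup. Put
\[
F_{ij}=N^jF_i\qquad(1\le i\le r+1,\ j\ge0).
\]
By Lemma \ref{L:exp}, $F_{ij}=(\gamma-1)^jF_i$ for every $\gamma\in K\setminus\{1\}$. Since $K$ is normal, each $F_{ij}$ is $G_1$-stable.
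\end{notn}

\section{The wild scale}

\subsection{Displacement ideals}
We return briefly to a general $X$. Let $\mathbf J$ be the set consisting of the $\cJ_H$ and of $\cO_{X_1}$. For $\gamma\in G$ of order $p$, let $\mathbf J_\gamma$ consist of $\cO_{X_1}$ and the $\cJ_H$ with $H$ normalized by $\gamma$.

\begin{defn}
For $1\le j\le p-1$, let $\cI_{\gamma,j}$ be the ideal on $X_1$ which, on $\gamma$-stable affine open sets, is
\[
\cI_{\gamma,j}=\sum_{\cJ\in\mathbf J_\gamma}\cJ^{-1}\cdot\big((\gamma-1)^jf:f\in\cJ\big).
\]
The \emph{displacement ideal} of $\gamma$ is $\cI_\gamma=\sum_{j=1}^{p-1}\cI_{\gamma,j}^{\,M/j}$.
\end{defn}

The operator $(\gamma-1)^j$ is linear over the $\gamma$-invariant functions. Hence these ideals commute with localization at invariants, and they glue. The term $\cJ=\cO_{X_1}$ of $\cI_{\gamma,1}$ shows that $\cI_\gamma$ is the unit ideal at every point not fixed by $\gamma$.

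\begin{const}\label{C:X2}
Let $X_2\to X_1$ be the normalized blowup of the product of the ideals
\begin{equation}\label{E:ideals}
\cI_\gamma^{\,j}\cJ^M+\cI_\gamma^{\,j'}\cJ'^{\,M},
\end{equation}
where $\gamma$ runs over the elements of order $p$, $\ \cJ,\cJ'\in\mathbf J$ and $0\le j,j'\le p-1$.
\end{const}

The list \eqref{E:ideals} is $G$-stable and includes each $\cI_\gamma$. So $G$ acts on $X_2$, and $X_2\to X$ is projective and an isomorphism over $X^\circ$.

For the rest of this section we assume Hypotheses \ref{H:local}. An element $\gamma$ of order $p$ fixes $x_1$ if and only if it lies in $K$. For $\gamma\notin K$, the ideals \eqref{E:ideals} are therefore already principal at $x_1$. In particular, $X_2=X_1$ near $x_1$ if $K=1$. \emph{We assume from now on that $K\ne1$.}

\begin{lem}\label{L:displacement}
Let $\fa\subset\cO_1$ be the ideal generated by the elements
\[
(\ell/\ell_i)^{M/j},\qquad \ell\in F_{ij},\quad1\le i\le r+1,\quad1\le j\le p-1.
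\]
Then $\fa$ is proper and $G_1$-stable, and $\fa\subset\cI_\gamma\cO_1\subset\overline{\fa}$ for every $\gamma\in K\setminus\{1\}$.
\end{lem}

\begin{proof}
Properness follows from Proposition \ref{P:stabilizer}, and stability from Notation \ref{N:wild}. By the remark after Notation \ref{N:levels}, the stalks at $x_1$ of the members of $\mathbf J_\gamma$ are exactly $\fj_1,\ldots,\fj_{r+1}$. Since $F_{ij}=(\gamma-1)^jF_i$, we get $\fa\subset\cI_\gamma\cO_1$.

For the other inclusion, put $\Phi_0=S$. For $m\ge1$, let $\Phi_m\subset S$ be the ideal generated by the products
\[
\prod_a(e_a/s_{i_a}),\qquad e_a\in F_{i_aj_a},\quad j_a\ge1,\quad\textstyle\sum_aj_a\ge m.
\]
The element $\gamma$ preserves each $\Phi_m$, fixes $y$ and the $t_i$, and satisfies $(\gamma-1)F_{ij}=F_{i,j+1}$. The rule
\[
(\gamma-1)(ff')=(\gamma-1)(f)\,f'+\gamma(f)\,(\gamma-1)(f')
\]
therefore gives $(\gamma-1)\Phi_m\subset\Phi_{m+1}$.

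By Proposition \ref{P:chart1}, any $f\in\fj_i$ has the form $f_0/b$, where $f_0\in\ell_iS_0\subset s_iS$ and $b\in S_0$ is a unit of $\cO_1$. After multiplying by conjugates, we may take $b$ to be $\gamma$-invariant. Then $(\gamma-1)^jf_0\in s_i\Phi_j$. This element has degree zero, so applying $\varphi$ gives
\[
\cI_{\gamma,j}\cO_1\subset\varphi(\Phi_j)\cO_1.
\]
Thus $\cI_{\gamma,j}^{M/j}\cO_1$ lies in the ideal generated by the products $z=\prod_a(e_a/\ell_{i_a})$ with $\sum_aj_a\ge M$. Since $(e_a/\ell_{i_a})^M\in\fa^{j_a}$, we have $z^M\in\fa^M$. Hence $z\in\overline\fa$.
\end{proof}

\subsection{Charts with the wild scale}
Fix $x_2\in X_2$ over $x_1$. Write $\cO_2$ for its local ring and $G_2\subset G_1$ for its stabilizer.

For $\gamma\in K\setminus\{1\}$, the ideal $\cI_\gamma\cO_2$ is principal. By Lemma \ref{L:displacement} it contains $\fa\cO_2$ and is integral over it. Dividing by a generator, and using that only the unit ideal has $1$ in its integral closure, we get $\cI_\gamma\cO_2=\fa\cO_2$. This ideal is generated by one of the generators of $\fa$, say
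\[
\delta=(\ell_*/\ell_{i_*})^{M/j_*},\qquad\ell_*\in F_{i_*j_*},\quad j_*\ge1.
\]
Let $\theta$ be an $M$th root of $\delta$, and let $\widetilde\cO$ be the integral closure of $\cO_2$ in $k(V)(\theta)$. Then $\widetilde\cO\cap k(V)=\cO_2$, and $\theta$ lies in the Jacobson radical of $\widetilde\cO$.

Introduce one more variable $\tau$, fixed by $G_1$. Extend the grading to $\bZ^{r+1}$, and extend $\varphi$ by $\varphi(\tau)=\theta$. Let $Q$ be the set of Laurent monomials $m$ in $t_1,\ldots,t_r,\tau$ with $\varphi(m)\in\widetilde\cO$, or equivalently with $\varphi(m)^M\in\cO_2$. Since $\cO_2$ is normal, $Q$ is cut out of $\bZ^{r+1}$ by finitely many integral linear inequalities. So $Q$ is an affine monoid, and it contains $\tau$ and the $t_i$. Put
\[
\mu_{ij}=s_i\tau^j,\qquad E=\sum_{i=1}^{r+1}\sum_{j=0}^{p-1}k[Q]\cdot F_{ij}/\mu_{ij}\ \subset\ W\otimes k[t^{\pm1},\tau^{\pm1}].
\]

\begin{lem}\label{L:free}
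For any two of the $\mu_{ij}$, one of their two ratios lies in $Q$. The $k[Q]$-module $E$ is free of rank $\dim V$, and the algebra $k[Q][E]$ is the polynomial ring on a basis.
\end{lem}

\begin{proof}
The element $\varphi(\mu_{ij})^M$ generates $\cI_\gamma^j\fj_i^M\cO_2$. By Construction \ref{C:X2}, the sum of any two of these principal ideals is principal, so one contains the other. This proves the first claim.

List the pairs $(i,j)$ so that $\mu_{ij}/\mu_{i'j'}\in Q$ whenever $(i,j)$ precedes $(i',j')$. Run through the list, and at each step add vectors of $F_{ij}$ so as to obtain a basis of the sum of the subspaces met so far. Since $F_{r+1,0}=W$, this produces a basis of $W$. If $e$ was added at step $(i,j)$, put $\mu_e=\mu_{ij}$. Each $F_{ij}$ lies in the span of those $e$ with $\mu_e/\mu_{ij}\in Q$. So the elements $e/\mu_e$ generate $E$, and they are algebraically independent over $k[Q]$.
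\end{proof}

Since $NF_{ij}=F_{i,j+1}$, the operator $D=N/\tau$ is a $k[Q]$-linear endomorphism of $E$, with $D^p=0$. The element $\exp(cN)$ of $K$ acts on $E$ by $\exp(c\tau D)$. In particular, $K$ acts trivially on $k[Q][E]$ modulo $\tau$. Define
\[
u=\ell_*/\mu_{i_*j_*},\qquad R=k[Q][E]\Big[y^{-1},\ \prod_{g\in KG_2}(gu)^{-1}\Big].
\]
This is a normal graded ring containing $S$, and $KG_2$ acts on it. Because $j_*\ge1$, we have
\begin{equation}\label{E:uDE}
u\in D(E).
\end{equation}

\begin{prop}\label{P:chart2}
The ring $\cO_2$ is a localization of $R_0$, and $K\subset G_2$.
\end{prop}

\begin{proof}
We first check that $\varphi(R)\subset\widetilde\cO$. For $\ell\in F_{ij}$ we have $(\ell/\ell_i)^M\in\fa^j\cO_2=\delta^j\cO_2$, so $\varphi(\ell/\mu_{ij})\in\widetilde\cO$. The factors of $y$ map to units, and $\varphi(u)^M=1$. An element $g\in G_2$ preserves $\fa\cO_2$ and $\fj_{i_*}\cO_2$, so $\varphi(gu)$ is a unit too. Finally, for $\gamma\in K$ we have $\gamma gu\equiv gu$ modulo $\tau$, and $\theta$ lies in the Jacobson radical. So $\varphi(\gamma gu)$ is a unit, and the claim follows.

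As $\varphi$ is the identity on $R_0\subset k(V)$, we get $R_0\subset\cO_2$. Let $\fp=R_0\cap\fm_{x_2}$ and $A=(R_0)_\fp$. This is a normal local ring, and it contains $\cO_1$ by Proposition \ref{P:chart1}.

In $R$, the elements $\ell_i/s_i$ and $u$ are units. Hence every generator of $\fa$ is a multiple of $\tau^M$, and $\delta$ is a unit times $\tau^M$. Taking degree zero parts gives $\fa A=\delta A$. Since $A$ is normal, Lemma \ref{L:displacement} gives $\cI_\gamma A=\delta A$ for all $\gamma\in K\setminus\{1\}$. Next, $\delta^j\ell_i^M$ is a unit times $\mu_{ij}^M$ in $R$. By Lemma \ref{L:free}, of any two such elements one divides the other in $R_0$. Thus all the ideals \eqref{E:ideals} are principal in $A$, and $A=\cO_2$ by Lemma \ref{L:recognize}.

For $\gamma\in K$ and $f\in R_0$, the element $(\gamma-1)f$ lies in $\tau R\cap R_0\subset\fp$. So $\gamma$ preserves $\fp$ and fixes $x_2$.
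\end{proof}

\subsection{The quotient by the wild stabilizer}

\begin{prop}\label{P:smooth}
The ring $R^K$ is smooth over $k[Q]$.
\end{prop}

\begin{proof}
Put $B=\Spec k[Q]$ and $U=\Spec R$. By Lemma \ref{L:free}, $U$ is open in the vector bundle $\Spec k[Q][E]$ over $B$. The group $\bG_{a,B}$ acts on this bundle by $\exp(aD)$. Let $\Gamma_\tau\subset\bG_{a,B}$ be the kernel of the monic additive polynomial
\[
\prod_{c\in\Gamma}(a-c\tau).
\]
It is a finite flat group scheme over $B$. The map $\Gamma\times B\to\Gamma_\tau$ given by $c\mapsto c\tau$ is surjective, is an isomorphism over $\tau\ne0$, and induces the action of $K$. It follows that $U$ is stable under $\Gamma_\tau$. Since $R\otimes_{k[Q]}\cO(\Gamma_\tau)$ has no $\tau$-torsion, it also follows that $R^{\Gamma_\tau}=R^K$.

We claim that $\Gamma_\tau$ acts freely on $U$. It suffices to show that the stabilizer scheme of every geometric point is trivial. A point with values in a field $\kappa$ gives a linear form $\xi:E\to\kappa$ with $\xi(u)\neq0$. By \eqref{E:uDE}, $\xi\circ D\ne0$. Let $m\ge1$ be maximal with $\xi\circ D^m\ne0$. Suppose that $\xi\circ\exp(aD)=\xi$, for an element $a$ of some $\kappa$-algebra. Composing with $D^{m-1}$ gives $a\,(\xi\circ D^m)=0$, and so $a=0$. This proves the claim.

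Therefore $U\to\Spec R^K$ is finite and faithfully flat \cite[Expos\'e V, Th\'eor\`eme 4.1]{SGA3}. Since $U$ is smooth over $B$, so is $\Spec R^K$ \cite[Tag 05B5]{Stacks}.
\end{proof}

\section{Resolving the quotient}

\subsection{The main theorem}
Let $\Delta\subset X_2/G$ be the complement of $X^\circ/G$.

\begin{thm}\label{T:main}
Let a finite group $G$ act faithfully and locally linearly on a smooth quasi-projective variety $X$. Suppose that for every $x\in X$, a Sylow $p$-subgroup of $G_x$ is exponential in $\GL(T_xX)$. Then $(X_2/G,\Delta)$ is locally toric, and $X/G$ has a log resolution.
\end{thm}

\begin{proof}
Let $x_2\in X_2$ lie over $x_1\in X_1$ and $x\in X$. If $G_x=1$, then $X_2/G$ is smooth at the image of $x_2$, and this image is not in $\Delta$. So assume $G_x\neq1$.

\textbf{Step 1:} Reduction to Hypotheses \ref{H:local}.

Put $V=T_xX$. By \eqref{E:hensel}, $G_x$ acts faithfully on $V$. The ideals $I_H$ with $H\not\subset G_x$ and $\cI_\gamma$ with $\gamma\notin G_x$ are trivial over $x$. So, over $x$, Constructions \ref{C:X1} and \ref{C:X2} for $G$ agree with those for $G_x$.

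The ring $\cO^h_{X,x}$ is obtained from $\cO_{X,x}$ by base change along the henselization of the invariant ring $\cO_{X,x}^{G_x}$. Both constructions commute with this base change. Indeed, it is ind-\'etale, and the operators $(\gamma-1)^j$ are linear over the invariants. The same holds for $(V,0)$. By \eqref{E:hensel}, the constructions for $X$ and $V$ therefore become $G_x$-equivariantly isomorphic over the henselian local ring.

The henselian local ring of $X_2/G$ at the image of $x_2$ is the ring of $G_{x_2}$-invariants in $\cO^h_{X_2,x_2}$. So we may replace $(X,G,x)$ by $(V,G_x,0)$, and use the notation of \S\S3--4.

\textbf{Step 2:} The local model.

If $K=1$, put $R=S$, $Q=\bN^r$, $\cO_2=\cO_1$ and $G_2=G_1$. In either case, Propositions \ref{P:chart1}, \ref{P:chart2} and \ref{P:smooth} show that $\cO_2$ is a localization of $R_0$ and that $A=R^K$ is smooth over $k[Q]$.

By Proposition \ref{P:stabilizer}, $G_2/K$ is abelian of order prime to $p$. It acts on $A$, preserves the grading and fixes $k[Q]$. So $A$ is graded by
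\[
\Lambda=Q^{\mathrm{gp}}\times\Hom(G_2/K,k^\times),
\]
a group without $p$-torsion. For this grading $A_0=R_0^{G_2}$, and $\cO_2^{G_2}$ is the localization of $A_0$ at a maximal ideal.

The $G_2$-norms of $\ell_1/s_1,\ldots,\ell_r/s_r$, and of $u$ when $K\ne1$, are homogeneous units of $A$. Their degrees span a subgroup of finite index in $\Lambda$. Thus Lemma \ref{L:toric} applies, and identifies the henselization of $\cO_2^{G_2}$ with that of a toric variety.

We have $I_HR=s_{i(H)}R$ for all $H\neq1$, and every $s_i$ divides $s_1$. So the preimage of $\Delta$ in $\Spec A$ is the zero set of $s_1\in Q$. By the last claim of Lemma \ref{L:toric}, $\Delta$ is the zero set of a monomial in the toric model. Hence $(X_2/G,\Delta)$ is locally toric.

\textbf{Step 3:} The resolution.

The morphism $X_2/G\to X/G$ is a proper morphism of quasi-projective varieties, so it is projective. It is an isomorphism over the smooth variety $X^\circ/G$. In particular, $\Delta$ contains the singular locus of $X_2/G$. Apply Theorem \ref{T:wlo}, and then blow up strata of the boundary to make its crossings simple.
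\end{proof}

\subsection{Consequences of the theorem}

\begin{thm}\label{T:linear}
Let $G\subset\GL(V)$ be a finite group with $p^2\nmid|G|$. Then $V/G$ has a log resolution. The same holds if a Sylow $p$-subgroup of $G$ is exponential.
\end{thm}

\begin{proof}
By Lemma \ref{L:exp}, the first hypothesis implies the second. A Sylow $p$-subgroup of a stabilizer is conjugate into a given Sylow $p$-subgroup of $G$, so it is exponential. Apply Example \ref{Ex:linear} and Theorem \ref{T:main}.
\end{proof}

\begin{cor}
Let $q$ be any power of $p$, and let $V$ be a direct sum of spaces of binary forms of degrees less than $p$. For every subgroup $G\subset\GL_2(\mathbb F_q)$, the quotient $V/G$ has a log resolution.
\end{cor}

\begin{proof}
Replace $G$ by its image in $\GL(V)$. Up to conjugacy, a Sylow $p$-subgroup consists of substitutions $f(z,w)\mapsto f(z+aw,w)$. In degrees less than $p$, Taylor's formula identifies such a substitution with $\exp(aN)$, where $N=w\,\partial/\partial z$ and $N^p=0$.
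\end{proof}

\begin{cor}
Let $Z$ be a smooth quasi-projective variety of positive dimension.
\begin{enumerate}
\item If $G\subset\mathfrak S_n$ and $p^2\nmid|G|$, then $Z^n/G$ has a log resolution. This includes $\Sym^nZ$ for $n<2p$.
\item For every $n$, there is a projective, generically \'etale alteration $Y\to\Sym^nZ$ of degree prime to $p$ with $Y$ smooth.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Example \ref{Ex:linear}, Lemma \ref{L:exp} and Theorem \ref{T:main}.

For (2), it suffices to resolve $Z^n/P$, where $P$ is a Sylow $p$-subgroup of $\mathfrak S_n$. The group $P$ is a product of groups $P_a\subset\mathfrak S_{p^a}$ acting on disjoint sets of factors, where $P_0=1$ and $P_{a+1}=P_a\wr\bZ/p$. Suppose that $Y_a\to Z^{p^a}/P_a$ is a projective resolution. Then
\[
Y_a^p/(\bZ/p)\longrightarrow Z^{p^{a+1}}/P_{a+1}
\]
is projective and birational, and its source has a resolution by (1). We conclude by induction on $a$ and by taking products.
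\end{proof}

\begin{rem}\label{R:limit}
Proposition \ref{P:stabilizer} holds for every finite group. The hypothesis on Sylow subgroups is needed for Proposition \ref{P:smooth}, where $K$ is governed by a single operator $D$, so that $\xi\circ D\ne0$ forces freeness. For a general action of $(\bZ/p)^2$ there are two operators $D_1,D_2$, and one needs $\xi\circ D_1$ and $\xi\circ D_2$ to be linearly independent. Dependence is a nonlinear condition on $\xi$, and our blowups do not remove it.
\end{rem}

\appendix

\section{Local lemmas}

We record two facts from commutative algebra that were used above.

\begin{lem}\label{L:recognize}
Let $Z\to Y$ be the normalized blowup of a nonzero ideal $\fb$ on a variety, and let $z\in Z$ lie over $y\in Y$. Let $A$ be a normal local ring with $\cO_{Y,y}\subset A\subset\cO_{Z,z}$, where the second inclusion is local. If $\fb A$ is principal, then $A=\cO_{Z,z}$.
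\end{lem}

\begin{proof}
Since $A$ is local, $\fb A=bA$ for some $b\in\fb_y$. Then $b$ also generates $\fb\cO_{Z,z}$. So $\cO_{Z,z}$ is a localization of the normalization $C$ of $\cO_{Y,y}[\fb_y/b]$. We have $C\subset A$, and an element of $C$ which is a unit in $\cO_{Z,z}$ is a unit in $A$.
\end{proof}

\begin{lem}\label{L:toric}
Let $\Lambda$ be a finitely generated abelian group without $p$-torsion, and let $Q$ be an affine monoid with a homomorphism to $\Lambda$. Let $A$ be a $\Lambda$-graded domain which is a smooth graded $k[Q]$-algebra. Suppose that the degrees of the homogeneous units of $A$ span a subgroup of finite index in $\Lambda$. Let $\cO$ be the henselization of $A_0$ at a maximal ideal $\fm$.

Then $\cO$ is isomorphic to the henselization of $k[P]$ at its vertex, for an affine monoid $P$ without nontrivial units. For each $q\in Q$, the zero set of $q$ in $\Spec(A\otimes_{A_0}\cO)$ is the preimage of the zero set of an element of $P$.
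\end{lem}

\begin{proof}
Put $\rho=\rank\Lambda$. The ring $A$ is finite over a Laurent polynomial ring in $\rho$ variables over $A_0$, so $\dim\cO=\dim A-\rho$.

Let $A'=A\otimes_{A_0}\cO$. Let $\Lambda'\subset\Lambda$ be the group of degrees of its homogeneous units, and let $\fn$ be the ideal generated by its homogeneous non-units. Since $A'_0=\cO$ is local, $\fn$ is a proper ideal. The graded piece $(A'/\fn)_\lambda$ has dimension one for $\lambda\in\Lambda'$ and is zero otherwise. Every homogeneous element of $\fn$ has a power with degree in $\Lambda'$, and this power lies in $\fm A'$. So $\fn$ is nilpotent modulo $\fm A'$.

The units of $\cO$ have roots of every order prime to $p$. We may therefore choose a homomorphism $e:\Lambda'\to(A')^\times$ with $e(\lambda)$ of degree $\lambda$. It identifies $A'/\fn$ with $k[\Lambda']$, which is smooth of dimension $\rho$.

After localizing $A$ at an element of $A_0\setminus\fm$, and $Q$ at a face, we may assume that the non-units of $Q$ lie in $\fn$. Write $Q=Q^\times\oplus\overline Q$, and let $Q^+$ be the set of non-units. Then $A/Q^+A$ is smooth over $k[Q^\times]$, so it is smooth over $k$, of pure dimension $\dim A-\rank\overline Q$. Its spectrum contains $\Spec(A'/\fn)$ as a smooth closed subscheme of codimension
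\[
m=\dim A-\rank\overline Q-\rho.
\]
The conormal module is a graded $k[\Lambda']$-module, so it has a homogeneous basis. Lift this basis to homogeneous elements $z_1,\ldots,z_m\in\fn$. Then $\fn/\fn^2$ is generated by $Q^+$ and the $z_i$.

Let $P\subset\overline Q\oplus\bN^m$ be the monoid of monomials in $\overline Q$ and the $z_i$ whose degree lies in $\Lambda'$. It is an affine monoid without nontrivial units, and its rank is $\rank\overline Q+m=\dim\cO$. Define
\[
\psi:k[P]\to\cO,\qquad w\mapsto w\cdot e(-\deg w).
\]
Nontrivial elements of $P$ map into $\fm\cO$. For every $n$, the ring $A'/\fn^n$ is spanned over $k$ by the products of the $e(\lambda)$ with monomials in $\overline Q$ and the $z_i$. Choose $n$ with $\fn^n\subset\fm^2A'$ and take degree zero parts. This shows that $k[P]\to\cO/\fm^2\cO$ is surjective.

Hence $\psi$ induces a surjection from the completion of $k[P]$ at its vertex onto $\widehat\cO$. The source is a normal domain of the same dimension as the target, so this map is an isomorphism. Thus $\psi$ is an isomorphism on henselizations.

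Finally, a positive power of any $q\in Q$ has degree in $\Lambda'$. That power is a unit of $A'$ times an element of $\psi(P)$.
\end{proof}

\end{document}
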